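\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\tr}{\mathrm{tr}}
\title{The cube inequality without minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a short proof of the weighted cube inequality, in all dimensions and with the optimal constant, that uses neither minimal hypersurfaces nor spinors.
\end{abstract}
\maketitle

\section{Introduction}

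Gromov's cube inequality \cite[Section~3.8]{Gromov} says that an $n$-manifold of positive scalar curvature cannot be wide in $n$ independent directions. Consider a compact oriented smooth Riemannian manifold $(X^n,g)$ and a continuous map
\[
F:(X,\partial X)\longrightarrow([-1,1]^n,\partial[-1,1]^n)
\]
of nonzero degree. If $d_i$ is the distance between the faces $B_i^\pm=F_i^{-1}(\pm1)$, the inequality reads
\begin{equation}\label{eq:classical}
\min_XR_g\le4\pi^2\frac{n-1}{n}\sum_{i=1}^nd_i^{-2}.
\end{equation}
For $n\le8$ it is due to Gromov \cite{Gromov}, who ran the Schoen--Yau dimension descent \cite{SY} with $\mu$-bubbles. For spin manifolds it is due to Wang--Xie--Yu \cite{WXY}.

The weighted version concerns
\[
\mathcal S_N(g,f)=R_g+2\Delta f-\Bigl(1+\frac1{N-n}\Bigr)|df|^2,\qquad N\in(-\infty,0)\cup(n,\infty],
\]
where expressions in $N$ are read as limits when $N=\infty$. Bi and Zhu \cite[Theorem~B]{BZ} obtained it for $\frac1N\le\min\{\frac1n,\frac{51-2n}{23n+26}\}$ by conformally blowing up the singular sets of the $\mu$-bubbles; related descent schemes appear in \cite{BW,WWXZ,Jia}. Bi \cite{Bi}, building on \cite{OAI}, settled the other values of $N$ by stratifying the singular sets and proving Hardy inequalities near them. The papers \cite{BZ} and \cite{Bi} together give the following result.

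\begin{theorem}[{\cite[Theorem~1.1]{Bi}}]\label{thm:cube}
For $N\in(-\infty,0)\cup(n,\infty]$ and $f\in C^\infty(X)$, the bound $\mathcal S_N(g,f)\ge\sigma>0$ implies
\begin{equation}\label{eq:cube}
\sigma\le4\pi^2\frac{N-1}{N}\sum_{i=1}^nd_i^{-2},
\end{equation}
and $(N-1)/N$ cannot be replaced by a smaller number.
\end{theorem}

The case $f=0$, $N\downarrow n$ is \eqref{eq:classical}. We prove Theorem~\ref{thm:cube} for all $N$ at once, without geometric measure theory, index theory or induction on the dimension. Besides basic measure theory and Sobolev spaces, the proof uses the theorems of Brouwer and Sard, linear elliptic regularity, and the leading term of the heat kernel expansion.

The starting point is a local computation. Let $u$ be a local diffeomorphism into $\R^n$, and let $V=(V_1,\dots,V_n)$ be the orthonormal frame in the polar decomposition of $du$. Then $\sum_iV_i\wedge du_i=0$. Differentiating this relation fixes the sign of the one indefinite quadratic term in the formula for $R_g$ in an orthonormal frame (Section~\ref{sec:frames}), and gives
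\begin{equation}\label{eq:model}
R_g+\frac n{n-1}|H|^2+2\sum_iV_i(H_i)\le0,\qquad H_i=\Div V_i.
\end{equation}
This takes the place of all $n$ steps of the descent. Moreover, $V$ is the derivative at $du$ of the trace norm $|\cdot|_\tr$. We can therefore prescribe $\Div(\rho V_i)$, for a weight $\rho$, through the Euler--Lagrange equation of $\int\rho|du|_\tr$ plus a term of order zero.

The difficulty is that the degree of a solution may concentrate on a null set, so that $du$ has full rank nowhere. We prevent this by letting the weight depend on the map:
\[
\rho=e^{-f}+\varepsilon(1-\Delta)^{-1}\nu,
\]
where $\nu$ is a normalized Jacobian of $u$. Comparing $u$ with its evolution under the heat equation bounds $\int\nu|du|$, and hence $\int\nu^{1+1/n}$. Thus $du$ has full rank on a set of positive measure (Section~\ref{sec:weight}). A weighted form of \eqref{eq:model} holds almost everywhere on this set, although $u$ is only in $W^{1,2}$ (Section~\ref{sec:blowup}). If \eqref{eq:cube} fails, this is impossible for small $\varepsilon$ (Section~\ref{sec:torus}).

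Several ingredients have precedents. The formula for $R_g$ in a frame is classical, and Nester \cite{Nester} combined it with a special choice of frame to study positivity of energy in dimension three. Stern \cite{Stern} replaced minimal surfaces by harmonic maps, also in dimension three. Coordinates are replaced by solutions of elliptic equations in \cite{OAI2}, where the final obstruction still comes from minimal slicings. Our functional is a vector-valued version of the Rudin--Osher--Fatemi functional \cite{ROF,DMSC}, and its term of order zero acts like the capillarity term in \cite{SY2}. The density argument in Section~\ref{sec:blowup} follows an idea of Calder\'on and Zygmund \cite{CZ}. The Riccati equation and the extremal example in Section~\ref{sec:torus} are those of the $\mu$-bubble method \cite{Gromov,Bi}.

\section{Frames and the trace norm}\label{sec:frames}

Until the proof of Theorem~\ref{thm:cube}, $(M^n,g)$ is a closed oriented Riemannian manifold with $n\ge2$. We integrate against the Riemannian volume and identify vectors with covectors.

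An $n$-tuple $p=(p_1,\dots,p_n)$ of vectors at $x$ is regarded as a linear map $T_xM\to\R^n$. We write $\langle p,p'\rangle=\sum_i\langle p_i,p_i'\rangle$ and $|p|^2=\langle p,p\rangle$. The largest singular value of $p$ is $\|p\|$, the smallest is $\lambda(p)$, and the sum of all of them is $|p|_\tr$. We say that $V$ \emph{calibrates} $p$ if $\|V\|\le1$ and $\langle V,p\rangle=|p|_\tr$.

After an orthogonal transformation of $\R^n$, we have $p_i=\lambda_iE_i$ with $E_i$ orthonormal and $\lambda_i\ge0$. Then $|p|_\tr-\langle W,p\rangle=\sum_i\lambda_i(1-\langle W_i,E_i\rangle)$. So if $V$ calibrates $p$, then $V_i=E_i$ whenever $\lambda_i>0$, and for all $\|W\|\le1$,
\begin{equation}\label{eq:calibration}
\sum_iV_i\wedge p_i=0,\qquad |p|_\tr-\langle W,p\rangle\ge\lambda(p)\bigl(n-\langle V,W\rangle\bigr)\ge0.
\end{equation}
If also $\lambda(p)>0$, then $V$ is orthonormal and the matrix $\langle V_i,p_j\rangle$ is positive definite. These conclusions are invariant under orthogonal transformations of $\R^n$.

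If $e$ is orthonormal and $\|W\|\le1$, then $|W|^2\le n$ and
\begin{equation}\label{eq:defect}
\Bigl|\operatorname{sym}\sum_i(e_i-W_i)\otimes e_i\Bigr|\le n-\langle e,W\rangle=\tfrac12|e-W|^2+\tfrac12\bigl(n-|W|^2\bigr),
\end{equation}
because the symmetric tensor on the left is positive semidefinite with trace $n-\langle e,W\rangle$.

For an array $\omega=(\omega_{aib})$ that is skew in $i,b$, put
\[
H_i(\omega)=\sum_a\omega_{aia},\qquad Q(\omega)=\sum_{a,i,b}\omega_{aib}\,\omega_{bia}.
\]

\begin{lemma}\label{lem:frame}
Let $e$ be a smooth local orthonormal frame and $\omega_{aib}=\langle\nabla_{e_a}e_i,e_b\rangle$, so that $H_i=\Div e_i$. Then
\[
R_g+|H|^2+2\sum_ie_i(H_i)+Q=0.
\]
\end{lemma}

\begin{proof}
Every vector field $Z$ satisfies
\[
\operatorname{Ric}(Z,Z)=\Div(\nabla_ZZ)-Z(\Div Z)-\operatorname{tr}(\nabla Z\circ\nabla Z).
\]
Sum over $Z=e_i$ and use $\sum_i\nabla_{e_i}e_i=-\sum_iH_ie_i$.
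\end{proof}

For $n\ge3$ the form $Q$ is indefinite. It becomes positive under the linear condition that expresses $\sum_ide_i\wedge du_i=0$ at a point where $du_i=\lambda_ie_i$.

\begin{lemma}\label{lem:sign}
Suppose $\lambda_1,\dots,\lambda_n>0$ and
\begin{equation}\label{eq:threeform}
\sum_{a,i,b}\lambda_i\,\omega_{aib}\,dz^a\wedge dz^b\wedge dz^i=0.
\end{equation}
Then $Q(\omega)\ge|H(\omega)|^2/(n-1)$, and $Q(\omega)=0$ only if $\omega=0$.
\end{lemma}

\begin{proof}
The terms of $Q$ with $i\in\{a,b\}$ vanish. Those with $a=b\ne i$ add up to
\[
\sum_i\sum_{a\ne i}\omega_{aia}^2\ge\frac{|H|^2}{n-1}.
\]
Group the other terms by the set $\{a,i,b\}$, say $\{1,2,3\}$. With $x=\omega_{123}$, $y=\omega_{231}$ and $z=\omega_{312}$, this set contributes $-2(xy+yz+zx)$, while \eqref{eq:threeform} gives
\begin{equation}\label{eq:triple}
\lambda_1(y+z)+\lambda_2(z+x)+\lambda_3(x+y)=0.
\end{equation}
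So two of the three sums have nonpositive product, say $(x+y)(x+z)\le0$. Hence
\[
-(xy+yz+zx)=x^2-(x+y)(x+z)\ge0.
\]
Equality forces $x=0$ and $yz=0$, and then $y=z=0$ by \eqref{eq:triple}. Thus $Q=0$ implies that all $\omega_{aia}$ and all entries with distinct indices vanish, which means $\omega=0$.
\end{proof}

\section{Blow-up at points of full rank}\label{sec:blowup}

Lemmas~\ref{lem:frame} and~\ref{lem:sign} give \eqref{eq:model} for smooth maps. We now prove a weighted version for measurable frames. Let $P_{xy}$ be parallel transport from $y$ to $x$ along the minimizing geodesic, defined for $y$ outside the cut locus of $x$. For a function $\rho$, write $d\rho(V)=(d\rho(V_1),\dots,d\rho(V_n))$.

\begin{proposition}\label{prop:pointwise}
Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be closed $1$-forms of class $L^2$, calibrated a.e.\ by a measurable $V$. Let $\rho\in W^{2,1}(M)$ with $\inf\rho>0$, and assume that $\beta_i=\Div(\rho V_i)$ lies in $W^{1,1}(M)$. Put
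\[
D(x,y)=n-\langle V(x),P_{xy}V(y)\rangle,\qquad
\Gamma_r(x)=\frac{\lambda(\alpha(x))}{r^{n+2}}\int_{B_r(x)}\rho(y)D(x,y)\,dy.
\]
If $\int_M\Gamma_r$ stays bounded as $r\downarrow0$, then a.e.\ on $\{\lambda(\alpha)>0\}$,
\begin{equation}\label{eq:pointwise}
R_g\rho-2\Delta\rho+2\langle V,d\beta\rangle+\frac n{n-1}\,\frac{|\beta-d\rho(V)|^2}{\rho}\le0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the point and the radii.} The nonnegative functions
\[
x\longmapsto\Gamma_r(x)+\sum_{k\ge2}2^{-k}\fint_{B_r(x)}\Gamma_{2^{-k}r}
\]
are bounded in $L^1$ as $r\downarrow0$. By Fatou's lemma, for a.e.\ $x_0$ there is a sequence $r\downarrow0$ along which, with $B_r=B_r(x_0)$,
\begin{equation}\label{eq:scales}
\Gamma_r(x_0)\le C,\qquad\fint_{B_r}\Gamma_{\delta r}\le\frac C\delta\quad\text{for }\delta=\tfrac14,\tfrac18,\dots.
\end{equation}
Fix such an $x_0$ at which $\lambda(\alpha)>0$ and $V$ calibrates $\alpha$. We may assume that it is a Lebesgue point of $\rho,d\rho,\Delta\rho,\beta,d\beta$ and an $L^2$ Lebesgue point of $\alpha$. Limits are taken along this sequence, and constants do not depend on $r$ or $\delta$.

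The statement is invariant under orthogonal transformations of $\R^n$. So we may choose normal coordinates with $\alpha_i(x_0)=\lambda_idx^i$, $\lambda_i>0$, and $V_i(x_0)=\partial_i$. Extend $V(x_0)$ by radial parallel transport to an orthonormal frame $E$. Then $E_i=\partial_i+O(|x|^2)$ and $\nabla E_i=O(|x|)$.

\emph{Step 2: the first-order limit.} Define matrices $T^r$ on the unit ball $\B\subset\R^n$ by
\[
V_i(x)=E_i(x)+r\sum_bT^r_{ib}(x/r)E_b(x).
\]
The first bound in \eqref{eq:scales} says that $\fint_{B_r}\rho\,(n-\langle E,V\rangle)\le Cr^2$. By \eqref{eq:defect},
\[
\int_\B\rho(rz)|T^r(z)|^2dz\le C,\qquad\int_\B|\operatorname{sym}T^r|\,dz\le Cr.
\]
Along a subsequence, $T^r$ therefore converges weakly in $L^2(\B)$ to a skew matrix $T$. Moreover $(\rho(r\,\cdot)-\rho(x_0))T^r\to0$ in $L^1(\B)$, by the Cauchy--Schwarz inequality for the measure $|\rho(rz)-\rho(x_0)|\,dz$. Put $\omega_{aib}=\partial_aT_{ib}$, as a distribution. Rescaling the equation $\Div(\rho(V_i-E_i))=\beta_i-\Div(\rho E_i)$ and passing to the limit gives
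\begin{equation}\label{eq:divT}
H(\omega)=h,\qquad\text{where }h=\frac{\beta-d\rho(V)}{\rho}(x_0)\in\R^n.
\end{equation}
By \eqref{eq:calibration}, the $2$-form $r^{-1}\sum_i(V_i-dx^i)\wedge\alpha_i$ equals $-r^{-1}\sum_idx^i\wedge\alpha_i$, so it is closed. As functions of $z=x/r$, the coefficients of $\alpha$ converge strongly in $L^2$. Hence the coefficients of this $2$-form converge, as distributions, to those of $\sum_{i,b}\lambda_iT_{ib}\,dz^b\wedge dz^i$. The limit is closed, which says that $\omega$ satisfies \eqref{eq:threeform}.

Equations \eqref{eq:threeform} and \eqref{eq:divT} form a first-order system with constant coefficients for the skew matrix $T$. Its symbol is injective. Indeed, an array $\omega'_{aib}=\xi_aT'_{ib}$ has $Q(\omega')=|H(\omega')|^2$, so by Lemma~\ref{lem:sign} it vanishes if it satisfies \eqref{eq:threeform} and $H(\omega')=0$. By elliptic regularity, $T$ is smooth in $\B$. Lemma~\ref{lem:sign} now gives
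\begin{equation}\label{eq:Qbound}
Q(\omega)\ge\frac{|h|^2}{n-1}\quad\text{on }\B.
\end{equation}

\emph{Step 3: a smooth frame close to $V$.} On $B_{r/2}$ define the smooth orthonormal frame $e_i=\sum_b\exp(rT(x/r))_{ib}E_b$. It satisfies
\begin{equation}\label{eq:connection}
\langle\nabla_{e_a}e_i,e_b\rangle=\omega_{aib}(x/r)+O(r).
\end{equation}
We claim that $\mathsf d=n-\langle e,V\rangle$ satisfies
\begin{equation}\label{eq:littleo}
\fint_{B_{r/2}}\rho\,\mathsf d=o(r^2).
\end{equation}

The set $A=\{\lambda(\alpha)\ge\frac12\lambda(\alpha(x_0))\}$ has density one at $x_0$, and $V$ is orthonormal a.e.\ on $A$. Fix $\delta$ as in \eqref{eq:scales}, and for $y\in B_{r/2}$ put $A_y=A\cap B_{\delta r}(y)$. Then $|A_y|/|B_{\delta r}(y)|\to1$ uniformly in $y$. Identify $n$-tuples with their matrices in the frame $E$, and let $\overline V(y)$ be the mean of $V$ over $A_y$. The matrices $T^r$ are bounded and weakly convergent in $L^2$, and the indicator functions of the balls $\{|z-z_0|<\delta\}$, $|z_0|\le\frac12$, form a compact subset of $L^2$. Therefore, uniformly in $y$,
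\[
\overline V(y)=I+r\fint_{|z-y/r|<\delta}T(z)\,dz+o(r).
\]
Since $T$ is Lipschitz on $\frac34\B$, we get $|e-\overline V|\le C\delta r$ for small $r$.

In the frame $E$ we have $P_{xy}=I+O(r^2)$ for $x,y\in B_r$. So \eqref{eq:defect} gives, for a.e.\ $x\in A_y$,
\[
|V(x)-V(y)|^2+\tfrac12\bigl(n-|V(y)|^2\bigr)\le4D(x,y)+Cr^4.
\]
Averaging over $x$ and using \eqref{eq:defect} again,
\[
\mathsf d(y)\le|e(y)-\overline V(y)|^2+4\fint_{A_y}D(x,y)\,dx+Cr^4.
\]
Multiply by $\rho(y)$ and integrate. By Fubini's theorem and \eqref{eq:scales}, for small $r$,
\[
\fint_{B_{r/2}}\rho\,\mathsf d\le C\delta^2r^2+C(\delta r)^2\fint_{B_r}\Gamma_{\delta r}+Cr^4\le C\delta r^2.
\]
As $\delta$ can be arbitrarily small, \eqref{eq:littleo} follows.

\emph{Step 4: testing the equation.} Take $0\le\chi\in C_c^\infty(\frac12\B)$ with $\int\chi\,dz=1$, and put $\chi_r(x)=r^{-n}\chi(x/r)$. Testing $\Div(\rho V_i)=\beta_i$ with $e_i\chi_r$ gives
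\begin{equation}\label{eq:tested}
\sum_i\int\bigl(\rho\,V_i(e_i\chi_r)+\beta_i\,e_i\chi_r\bigr)=0.
\end{equation}
By \eqref{eq:defect} and \eqref{eq:connection}, the function
\[
\sum_i(e_i-V_i)(e_i\chi_r)=\sum_i\nabla^2\chi_r(e_i-V_i,e_i)+\sum_i\langle\nabla\chi_r,\nabla_{e_i-V_i}e_i\rangle
\]
is bounded in absolute value by $Cr^{-n}(r^{-2}\mathsf d+r^{-1}\mathsf d^{1/2})$. By \eqref{eq:littleo} and the Cauchy--Schwarz inequality, its integral against $\rho$ tends to zero. We may thus replace $V_i$ by $e_i$ in \eqref{eq:tested}, with an error $o(1)$. Integrating by parts, with $H_i=\Div e_i$,
\[
\int\chi_r\Div Z\longrightarrow0,\qquad Z=\nabla\rho+\sum_i(\rho H_i-\beta_i)e_i.
\]
Lemma~\ref{lem:frame}, applied to $e$, gives
\[
2\Div Z=2\Delta\rho-R_g\rho-2\langle e,d\beta\rangle+\rho|H|^2-2H\cdot(\beta-d\rho(e))-\rho Q.
\]
By \eqref{eq:divT} and \eqref{eq:connection}, $H=h+O(r)$ and $Q=Q(\omega(x/r))+O(r)$. Since $x_0$ is a Lebesgue point, the limit is
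\[
2\Delta\rho-R_g\rho-2\langle V,d\beta\rangle=\rho\Bigl(|h|^2+\int\chi\,Q(\omega)\,dz\Bigr)\quad\text{at }x_0.
\]
Together with \eqref{eq:Qbound}, this is \eqref{eq:pointwise}.
\end{proof}

\section{Choice of the weight}\label{sec:weight}

Let $\T$ be the quotient of $\R^n$ by a lattice. We fix the following data:
\begin{itemize}
\item a function $f\in C^\infty(M)$ and a smooth map $\vartheta:M\to\T$ of nonzero degree;
\item a closed neighborhood $Y$ of $0$ in $\T$;
\item functions $\Phi_1,\dots,\Phi_n\in C^1(\R)$ with $\Phi_i(0)=0$, whose derivatives lie between two positive constants.
\end{itemize}
Write $\Phi(w)=(\Phi_1(w_1),\dots,\Phi_n(w_n))$ and fix $0<\varepsilon<1$. To a map $w:M\to\R^n$ and a probability density $\nu$ on $M$ we associate
\begin{equation}\label{eq:unknowns}
u=\vartheta+w,\qquad\beta=e^{-f}\Phi(w),\qquad\psi=(1-\Delta)^{-1}\nu,\qquad\rho=e^{-f}+\varepsilon\psi.
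\end{equation}
Then $\psi\ge0$, $\int\psi=1$, and
\begin{equation}\label{eq:superharmonic}
\Delta\rho=\Delta e^{-f}+\varepsilon\psi-\varepsilon\nu\le C\rho-\varepsilon\nu.
\end{equation}
Recall that $(1-\Delta)^{-1}:L^p\to W^{2,p}$ is bounded for $1<p<\infty$ \cite[Chapter~9]{GT}.

We first solve $\Div(\rho V)=\beta$ in finite dimensions. Let $\mathcal E_j$ be the space of $\R^n$-valued combinations of the first $j$ eigenfunctions of $\Delta$. Choose a smooth $n$-form $\Omega$ on $\T$, supported in $Y$, with $\int\Omega=1$. For $w\in\mathcal E_j$ we always take
\[
\nu=\frac{|u^*\Omega|}{\int_M|u^*\Omega|}.
\]
The denominator is at least $|\deg\vartheta|\ge1$. So $\nu$ and $\rho$ depend continuously on $w$ in the uniform norm, and
\begin{equation}\label{eq:jacobian}
\nu\le C\lambda(du)|du|^{n-1},\qquad\nu=0\ \text{ on }\{u\notin Y\}.
\end{equation}
The degree enters only here. Constants in this section do not depend on $j$.

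\begin{lemma}\label{lem:galerkin}
For every $j$ there are $w\in\mathcal E_j$ and a measurable $V$, calibrating $du$ a.e., such that
\begin{equation}\label{eq:galerkin}
\int\bigl(\rho\langle V,d\phi\rangle+\beta\cdot\phi\bigr)=0\quad\text{for all }\phi\in\mathcal E_j.
\end{equation}
They satisfy $\int(\rho|du|_\tr+|w|^2)\le C$.
\end{lemma}

\begin{proof}
For $\delta>0$ put $V^\delta=du\,(\delta^2+du^*du)^{-1/2}$. Then $\|V^\delta\|\le1$ and $\langle V^\delta,du\rangle\ge\max\{0,|du|_\tr-n\delta\}$. With $V^\delta$ in place of $V$, the left side of \eqref{eq:galerkin} equals $\langle\mathcal F(w),\phi\rangle_{L^2}$ for a continuous vector field $\mathcal F$ on $\mathcal E_j$. Since $dw=du-d\vartheta$ and $\int\rho\le C$,
\[
\langle\mathcal F(w),w\rangle_{L^2}\ge\int\rho\langle V^\delta,du\rangle+c\|w\|_2^2-C.
\]
So $\mathcal F$ points outward on a sphere whose radius does not depend on $\delta$. By Brouwer's theorem it has a zero inside. Let $\delta\downarrow0$ along a sequence for which these zeros converge in $\mathcal E_j$ and the $V^\delta$ converge weak-$*$ in $L^\infty$. The limit has the stated properties.
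\end{proof}

A subscript $t$ denotes the heat semigroup of the Hodge Laplacian, on functions or on $1$-forms. It is self-adjoint, commutes with $d$ and preserves $\mathcal E_j$. Let $G_t$ and $K_t$ be its kernels on functions and on $1$-forms. For small $t$,
\begin{equation}\label{eq:kernel}
\begin{gathered}
|K_t(x,y)-G_t(x,y)P_{xy}|\le Ct\,(G_t(x,y)+1),\\
G_t(x,y)\ge ct^{-n/2}\quad\text{if }\dist(x,y)\le\sqrt t.
\end{gathered}
\end{equation}
Both bounds follow from the short-time expansions of the two kernels, whose leading terms agree up to the factor $P_{xy}$; see \cite[Theorems~2.26 and~2.30]{BGV}. Put
\begin{equation}\label{eq:gap}
\mathcal D(t)=\iint G_t(x,y)\rho(y)\bigl(|du(x)|_\tr-\langle P_{xy}V(y),du(x)\rangle\bigr)\,dy\,dx.
\end{equation}
The integrand is nonnegative by \eqref{eq:calibration}.

\begin{lemma}\label{lem:estimates}
The solutions of Lemma~\ref{lem:galerkin} satisfy $\int(|dw|^2+\varepsilon\nu^{1+1/n})\le C$, and $\mathcal D(t)\le Ct$ for $0<t\le1/C$.
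\end{lemma}

\begin{proof}
By \eqref{eq:superharmonic}, $\partial_t\rho_t\le C\rho_t$, so $\rho_t\le e^{Ct}\rho$. With \eqref{eq:kernel} and $\rho\ge c$, this gives
\[
\Bigl|(\rho V)_t(x)-\int G_t(x,y)\rho(y)P_{xy}V(y)\,dy\Bigr|\le Ct\rho(x).
\]
Since $\int\rho|du|_\tr\le C$, it follows that
\[
\mathcal D(t)\le\int\rho_t|du|_\tr-\int\rho\langle V,(du)_t\rangle+Ct.
\]
Now $(du)_t=du+d(w_t-w)+O(t)$, because $d\vartheta$ is a fixed smooth form. Using $\langle V,du\rangle=|du|_\tr$ and \eqref{eq:galerkin} with $\phi=w_t-w$, we obtain
\begin{equation}\label{eq:key}
0\le\mathcal D(t)\le\int(\rho_t-\rho)|du|_\tr+\int\beta\cdot(w_t-w)+Ct.
\end{equation}
Divide by $t$ and let $t\downarrow0$. By \eqref{eq:superharmonic},
\[
\varepsilon\int\nu|du|_\tr+\int\langle d\beta,dw\rangle\le C.
\]
Here $\nu^{1/n}\le C|du|_\tr$ by \eqref{eq:jacobian}, and $\langle d\beta,dw\rangle\ge c|dw|^2-C|w|^2$ by the bounds on $\Phi_i'$. This proves the first estimate. It implies $|\int\beta\cdot(w_t-w)|\le t\|d\beta\|_2\|dw\|_2\le Ct$. Since also $\rho_t-\rho\le Ct\rho$, the second estimate follows from \eqref{eq:key}.
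\end{proof}

\begin{proposition}\label{prop:existence}
There are $w\in W^{1,2}(M,\R^n)$, a probability density $\nu\in L^{1+1/n}(M)$ and a measurable $V$ such that, in the notation \eqref{eq:unknowns}, the following hold a.e.\ on $\{\nu>0\}$: $u\in Y$, $\lambda(du)>0$, $V$ calibrates $du$, and \eqref{eq:pointwise} is satisfied.
\end{proposition}

\begin{proof}
Put $q=1+1/n$, and mark the solutions of Lemma~\ref{lem:galerkin} with a superscript $j$. By Lemma~\ref{lem:estimates}, along a subsequence,
\[
w^j\rightharpoonup w\ \text{in }W^{1,2},\quad
\nu^j\rightharpoonup\nu\ \text{in }L^q,\quad
V^j\overset{*}{\rightharpoonup}V\ \text{in }L^\infty,\quad
|du^j|_\tr\rightharpoonup m\ \text{in }L^2.
\]
By Rellich's theorem we may assume that $w^j\to w$ in $L^2$ and a.e., and that $\rho^j\to\rho$ in $L^q$. The limit $\nu$ is a probability density, $\rho\in W^{2,q}$ and $\beta\in W^{1,2}$. By convexity, $\|V\|\le1$ and $m\ge|du|_\tr$. Since $\bigcup_j\mathcal E_j$ is dense in $C^1$, \eqref{eq:galerkin} gives $\Div(\rho V)=\beta$.

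For fixed $t$, the functions $\int G_t(x,y)\rho^j(y)\,dy$ and $\int G_t(x,y)\rho^j(y)P_{xy}V^j(y)\,dy$ of $x$ are uniformly bounded and converge pointwise, hence in $L^2$. So the bound on \eqref{eq:gap} passes to the limit:
\[
\iint G_t(x,y)\rho(y)\bigl(m(x)-\langle P_{xy}V(y),du(x)\rangle\bigr)\,dy\,dx\le Ct.
\]
The integral in $y$ is nonnegative and tends to $\rho\,(m-\langle V,du\rangle)$ a.e.\ along a sequence $t\downarrow0$. By Fatou's lemma, $m=\langle V,du\rangle\le|du|_\tr$. Thus $m=|du|_\tr$, and $V$ calibrates $du$. Taking $t=r^2$ and using \eqref{eq:calibration} and \eqref{eq:kernel}, we find $\int\Gamma_r\le C$ for $\alpha=du$. Proposition~\ref{prop:pointwise} now gives \eqref{eq:pointwise} a.e.\ outside $S=\{\lambda(du)=0\}$.

It remains to show that $\nu=0$ a.e.\ on $S$ and on $\{u\notin Y\}$. The function $|p|_\tr-\lambda(p)$ is convex, since it is the maximum of $\langle W,p\rangle$ over all $W$ of rank less than $n$ with $\|W\|\le1$. By weak lower semicontinuity and $m=|du|_\tr$,
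\[
\int_S|du|_\tr\le\liminf_j\int_S\bigl(|du^j|_\tr-\lambda(du^j)\bigr)=\int_S|du|_\tr-\limsup_j\int_S\lambda(du^j).
\]
So $\lambda(du^j)\to0$ in $L^1(S)$, while $du^j$ is bounded in $L^2$. By \eqref{eq:jacobian}, $\nu^j\to0$ in measure on $S$. The same is true on $\{u\notin Y\}$, since $Y$ is closed and $u^j\to u$ a.e. As $\nu^j$ is bounded in $L^q$ with $q>1$, its weak limit vanishes on both sets.
\end{proof}

\section{From the torus to the cube}\label{sec:torus}

Taking $\varepsilon$ small gives an inequality on closed manifolds.

\begin{proposition}\label{prop:torus}
Let $f,\vartheta,Y,\Phi$ be as in Section~\ref{sec:weight}, and let $N\in(-\infty,0)\cup(n,\infty]$. There is no $s>0$ such that
\begin{equation}\label{eq:torus}
\mathcal S_N(g,f)(x)+\frac N{N-1}|\Phi(w)|^2-2\sum_i\Phi_i'(w_i)|d\vartheta_i(x)|\ge s
\end{equation}
for all $(x,w)\in M\times\R^n$ with $\vartheta(x)+w\in Y$.
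\end{proposition}

\begin{proof}
Suppose there is such an $s$, and apply Proposition~\ref{prop:existence}. In this proof, constants do not depend on $\varepsilon$. Consider a point of $\{\nu>0\}$ at which the conclusions of that proposition hold, and abbreviate
\[
\Phi=\Phi(w),\qquad b=df(V),\qquad\Sigma=\sum_i\Phi_i'(w_i)|d\vartheta_i|\le C.
\]
At this point $V$ is orthonormal and $\langle V_i,du_i\rangle>0$ for each $i$. Hence $|b|=|df|$ and $\langle V,d\beta\rangle\ge-e^{-f}(\Sigma+\Phi\cdot b)$. Also, for every $h\in\R^n$,
\[
\frac{|\beta-d\rho(V)|^2}{\rho}\ge2h\cdot(\beta-d\rho(V))-\rho|h|^2.
\]
Insert these bounds and $\rho=e^{-f}+\varepsilon\psi$ into \eqref{eq:pointwise}. Since $-\Delta\psi=\nu-\psi$,
\begin{equation}\label{eq:linearized}
2\varepsilon\nu+e^{-f}\mathcal R(h)\le C(1+|h|^2)\,\varepsilon(\psi+|d\psi|),
\end{equation}
where
\[
\mathcal R(h)=R_g+2\Delta f-2|df|^2-2\Sigma-2\Phi\cdot b+\frac n{n-1}\bigl(2h\cdot(\Phi+b)-|h|^2\bigr).
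\]

We claim that $\mathcal R(h)\ge s$ for some $h$ with $|h|\le C$. With $\kappa=1+\max|df|$ and $\Phi\ne0$, the vector $h=\kappa\Phi/|\Phi|$ gives $\mathcal R(h)\ge2|\Phi|-C$. This proves the claim when $|\Phi|$ exceeds a fixed constant. Otherwise take $h=\Phi+b$. Then
\[
\mathcal R(h)=\mathcal S_N(g,f)+\frac N{N-1}|\Phi|^2-2\Sigma+\Bigl(\frac{|h|^2}{n-1}+\frac{|b|^2}{N-n}-\frac{|h-b|^2}{N-1}\Bigr).
\]
The bracket is nonnegative. This is clear for $N=\infty$, and for $N<0$ or $n<N<\infty$ it equals
\[
\frac{|(N-n)h+(n-1)b|^2}{(n-1)(N-n)(N-1)}\ge0.
\]
Since $u\in Y$, the claim follows from \eqref{eq:torus}.

By \eqref{eq:linearized},
\begin{equation}\label{eq:final}
2\varepsilon\nu+se^{-f}\le C\varepsilon(\psi+|d\psi|)\quad\text{a.e.\ on }\{\nu>0\}.
\end{equation}
In particular, $0\le(1-\Delta)\psi=\nu\le C(\psi+|d\psi|)$ a.e.\ on $M$. Starting from $\psi\in W^{2,1+1/n}$, finitely many applications of the Sobolev embedding and $L^p$ regularity give $\psi\in W^{2,2n}$. By interpolation,
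\[
\|\psi\|_{W^{2,2n}}\le C\|\psi\|_{W^{1,2n}}\le\tfrac12\|\psi\|_{W^{2,2n}}+C\|\psi\|_{L^1}.
\]
As $\|\psi\|_{L^1}=1$, we get $\|\psi\|_{C^1}\le C$. The set $\{\nu>0\}$ has positive measure, so \eqref{eq:final} gives $s\le C\varepsilon$. This is false for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Put $c_N=N/(N-1)>0$. If $n=1$, some component of $X$ is an interval of length at least $d_1$, and $2f''\ge c_Nf'^2+\sigma$ on it. Then $\arctan(\sqrt{c_N/\sigma}\,f')$ has derivative at least $\sqrt{c_N\sigma}/2$. So $d_1\le2\pi/\sqrt{c_N\sigma}$, which is \eqref{eq:cube}.

Let $n\ge2$ and suppose that \eqref{eq:cube} fails. Choose $\ell_i,\eta>0$ such that
\[
\ell_i+4\eta<\frac{d_i}2,\qquad s:=\sigma-\sum_i\sigma_i>0,\quad\text{where }\sigma_i=\frac{\pi^2}{c_N\ell_i^2}.
\]
Smoothing and slightly rescaling $\min\{\dist(\cdot,B_i^-),d_i\}-d_i/2$ gives $\tau_i\in C^\infty(X)$ with $|d\tau_i|\le1$ and $\pm\tau_i>\ell_i+4\eta$ on $B_i^\pm$. Let $\T=\prod_i\R/d_i\mathbb Z$. Choose smooth functions $\gamma_i$ on $\R/d_i\mathbb Z$ with $|\gamma_i|\le\ell_i+4\eta$ and $\gamma_i(t)=t$ for $|t|\le\ell_i+3\eta$, and set
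\[
M=\{(x,\vartheta)\in X\times\T:\ \tau_i(x)=\gamma_i(\vartheta_i)\text{ for all }i\}.
\]
This set misses $\partial X\times\T$. After adding small constants to the $\tau_i$, it is a regular level set by Sard's theorem, and hence a closed oriented $n$-manifold.

Over the box $\{|\vartheta_i|<\ell_i+3\eta\text{ for all }i\}$, the manifold $M$ is the graph of $\tau=(\tau_1,\dots,\tau_n)$. So the degree of the projection $\vartheta:M\to\T$ is, up to sign, the degree of $\tau$ at $0$. The latter equals $\deg F\ne0$, because the linear homotopy from $\tau$ to $F$ has no zero on $\partial X$. Give $M$ a smooth metric and a smooth function that agree with $g$ and $f$ near
\[
M_0=\{|\vartheta_i|\le\ell_i+2\eta\text{ for all }i\}\subset M,
\]
and denote them by the same letters. On $M_0$ we have $\mathcal S_N(g,f)\ge\sigma$ and $|d\vartheta_i|\le1$.

Let $Y=[-\eta,\eta]^n$. For $\Lambda>\max_i\sigma_i$, define odd functions $\Phi_i$ by
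\[
2\Phi_i'=\min\{c_N\Phi_i^2+\sigma_i,\ \Lambda\},\qquad\Phi_i(0)=0.
\]
Without the truncation, the solution would be a multiple of $\tan(\pi t/2\ell_i)$, which blows up at $\pm\ell_i$. Hence $2\Phi_i'(t)=\Lambda$ for $|t|\ge\ell_i$.

Suppose $x\in M$ and $\vartheta(x)+w\in Y$. If $x\in M_0$, the left side of \eqref{eq:torus} is at least $\sigma-\sum_i\sigma_i=s$. If $x\notin M_0$, then $|w_i|>\ell_i+\eta$ for some $i$, so $|\Phi(w)|\ge\eta\Lambda/2$. The left side of \eqref{eq:torus} is then at least $c_N\eta^2\Lambda^2/4-C\Lambda-C$, with $C$ independent of $\Lambda$. Thus \eqref{eq:torus} holds for large $\Lambda$, contradicting Proposition~\ref{prop:torus}. This proves \eqref{eq:cube}.

Optimality is shown by the example in \cite{Bi}. For $g=dt^2+e^{2\varphi(t)}|dx|^2$ and $f=(n-N)\varphi$, one computes
\[
\mathcal S_N(g,f)=-2(N-1)\varphi''-N(N-1)\varphi'^2.
\]
This equals $4(N-1)/N$ when $\varphi=\frac2N\log\cos t$. For $N=\infty$, the flat metric with $f=-2\log\cos t$ gives the value $4$. On $[-a,a]\times[-L,L]^{n-1}$ with $a<\pi/2$, we have $d_1=2a$, and $d_i\to\infty$ for $i\ge2$ as $L\to\infty$. The right side of \eqref{eq:cube} therefore tends to $4(N-1)/N$ as $L\to\infty$ and then $a\uparrow\pi/2$.
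\end{proof}

\begin{thebibliography}{99}

\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, \emph{Heat kernels and Dirac operators}, Grundlehren Math. Wiss. 298, Springer, 1992.

\bibitem{Bi} Y.~Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.

\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{CZ} A.~P.~Calder\'on and A.~Zygmund, \emph{Local properties of solutions of elliptic partial differential equations}, Studia Math. \textbf{20} (1961), 171--225.

\bibitem{DMSC} J.~Duran, M.~Moeller, C.~Sbert and D.~Cremers, \emph{Collaborative total variation: a general framework for vectorial TV models}, SIAM J. Imaging Sci. \textbf{9} (2016), 116--151.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

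\bibitem{Gromov} M.~Gromov, \emph{Four lectures on scalar curvature}, in: Perspectives in scalar curvature, Vol.~1, World Scientific, 2023, 1--514.

\bibitem{Jia} R.~Jia, \emph{The Schoen--Yau--Schick obstruction in all dimensions}, arXiv:2611.24429.

\bibitem{Nester} J.~M.~Nester, \emph{A positive gravitational energy proof}, Phys. Lett. A \textbf{139} (1989), 112--114.

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint (2026), result 336 at github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint (2026), result 335 at github.com/openai/math.

\bibitem{ROF} L.~Rudin, S.~Osher and E.~Fatemi, \emph{Nonlinear total variation based noise removal algorithms}, Phys. D \textbf{60} (1992), 259--268.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

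\bibitem{SY2} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{Stern} D.~Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. \textbf{122} (2022), 259--269.

\bibitem{WWXZ} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{WXY} J.~Wang, Z.~Xie and G.~Yu, \emph{A proof of Gromov's cube inequality on scalar curvature}, J. Differential Geom. \textbf{128} (2024).

\end{thebibliography}
\end{document}
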